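\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfntn}[thrm]{Definition}
\numberwithin{equation}{section}
\newcommand{\dt}{\delta t}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\E}{\mathcal E}
\newcommand{\Ss}{\mathbb S}
\newcommand{\RR}{\mathcal R}
\newcommand{\mm}{\mathfrak m}
\newcommand{\tu}{\tilde u}
\newcommand{\ov}{\overline}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\sD}{\sum_\sigma |D_\sigma|\,}

\begin{document}

\title[A convergent pressure correction scheme]{An unconditionally convergent pressure correction scheme for compressible barotropic Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a pressure correction scheme for the isentropic compressible Navier-Stokes equations, discretized by Crouzeix-Raviart finite elements and upwind finite volumes.
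The scheme is unconditionally stable, and we prove that a subsequence of its solutions converges to a renormalized weak solution when the space and time steps tend to zero independently of each other.
The result holds for all finite energy data, for every adiabatic exponent $\gamma>1$ in two dimensions and every $\gamma>4/3$ in three dimensions, so that the case of air is covered.
No artificial pressure is used, and no bound on the discrete solutions is assumed.
In three dimensions, convergence to a weak solution was previously known for fully implicit schemes and $\gamma>3$.
\end{abstract}

\maketitle

\section{Introduction}

We consider the barotropic compressible Navier-Stokes equations
\begin{equation}\label{ns}
\left|\begin{array}{l}
\partial_t\rho+\dv(\rho u)=0,\\[1ex]
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla p-\dv\Ss(u)=0,\\[1ex]
p=\wp(\rho)=a\rho^\gamma,
\end{array}\right.
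\end{equation}
in $\Omega_T=(0,T)\times\Omega$, with $u=0$ on $\partial\Omega$.
Here $\Omega\subset\R^d$, $d=2$ or $3$, is a bounded Lipschitz polygon or polyhedron, $a>0$ and $\gamma>1$.
The viscous term is written with $\Ss(u)=\mu\nabla u+\lambda(\dv u)I$, $\mu>0$, $\lambda\ge0$, which has the same divergence as the Newtonian stress.
We set $H(z)=az^\gamma/(\gamma-1)$.
The initial data are only supposed to satisfy
\[
\rho_0\ge0,\qquad E_0=\int_\Omega\Big(\tfrac12\rho_0|u_0|^2+H(\rho_0)\Big)<\infty .
\]

Pressure correction methods replace the coupled system by a linear problem for the velocity and a scalar problem for the pressure.
Gallou\"et, Gastaldo, Herbin and Latch\'e \cite{GGHL} built such a scheme for \eqref{ns} and proved that it preserves the positivity of the density and satisfies an energy estimate for any time step.
The low Mach number limit of related schemes is studied in \cite{HLS}.
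Their convergence to weak solutions is known for incompressible flows (see \cite{GHLM}) but, to our knowledge, not for \eqref{ns}.

For fully implicit schemes, Karper \cite{Ka} proved convergence to a weak solution when $\gamma>3$; see also \cite{KN}.
For smaller exponents, one has convergence to measure-valued solutions \cite{FL}, error estimates when a smooth solution exists \cite{GHMN}, and convergence in the stationary case for $\gamma>3/2$, with an artificial pressure \cite{PS}.
The recent result \cite{FLSY} on heat conducting fluids assumes uniform bounds on the discrete solutions.
At the continuous level, weak solutions exist for $\gamma>d/2$ by the theory of Lions and Feireisl \cite{Li,Fe,FNP}.
In three dimensions, two recent preprints lower this threshold to $4/3$ on the torus (Hong, Peng and Zhu \cite{HPZ}) and to $9/8$ in the whole space (Liu and Zhang \cite{LZ}).

Our purpose is to pass from unconditional stability to unconditional convergence.
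We work with the simplicial discrete spaces of \cite{GGHL} and with a modified algorithm, and we prove (Theorem \ref{main}) that it converges when
\begin{equation}\label{range}
d=2,\ \gamma>1\qquad\mbox{or}\qquad d=3,\ \gamma>4/3 .
\end{equation}
The limit is a solution in the following sense, where $\pi_b(z)=zb'(z)-b(z)$.

\begin{dfntn}\label{def}
A renormalized weak solution of \eqref{ns} is a pair $\rho\in L^\infty(0,T;L^\gamma(\Omega))$, $\rho\ge0$, $u\in L^2(0,T;H^1_0(\Omega)^d)$ such that:
\begin{enumerate}
\item[(i)] for $b(z)=z$ and for every $b\in C^1([0,\infty))$ with $b'$ compactly supported,
\[
\partial_tb(\rho)+\dv(b(\rho)u)+\pi_b(\rho)\dv u=0
\]
holds against test functions in $C_c^\infty([0,T)\times\R^d)$, with initial value $b(\rho_0)$, the functions $\rho$ and $u$ being extended by zero;
\item[(ii)] the momentum balance holds against test functions in $C_c^\infty([0,T)\times\Omega)^d$, with initial value $\rho_0u_0$;
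\item[(iii)] $\int_\Omega(\frac12\rho|u|^2+H(\rho))(t)+\int_0^t\!\int_\Omega\Ss(u):\nabla u\le E_0$ for a.e. $t$.
\end{enumerate}
\end{dfntn}

Two difficulties appear for small $\gamma$.
First, the effective viscous flux identity has to be proved with truncations of the density.
At the discrete level, these satisfy the renormalized equation only up to a numerical dissipation which is merely bounded in $L^1$, and which cannot be paired with the unbounded potential $\Delta^{-1}\dv(\rho u)$.
We truncate this potential, in the spirit of Boccardo and Murat \cite{BM}.
Second, for $\gamma\le3/2$, the energy does not prevent concentrations of $\rho u\otimes u$.
Here we use the test field introduced in \cite{HPZ}, which is inspired by Serre's compensated integrability \cite{Se}.
We localize it, and we show that the resulting estimate withstands the consistency errors of the scheme for densities up to the inverse of the discretization step.
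Larger densities are controlled by the numerical dissipation.

Section \ref{sec:gen} contains two general results, on the upwind mass balance and on the test field.
The scheme is presented and shown to be stable in Section \ref{sec:scheme}.
Its convergence is proved in Section \ref{sec:conv}.

\section{Two general results}\label{sec:gen}

\subsection{The discrete spaces}

We consider a conforming simplicial mesh of $\Omega$, of size $h=\max_K h_K$, in a shape regular family.
Quasi-uniformity is not required.
We write $A\lesssim B$ when $A\le CB$, where $C$ depends only on the data, on the shape regularity, and on the subdomains, cut-off functions or renormalizing functions which have been fixed.
We write $\|\cdot\|_q$ for the norm of $L^q$ in space, and $L^sL^q$ for $L^s(0,T;L^q)$.

The set of faces of $K$ is $\E(K)$.
For $\sigma\in\E(K)$, we denote by $n_{K,\sigma}$ the outward normal, by $x_\sigma$ and $x_K$ the mass centers of $\sigma$ and $K$, and by $x_K^\sigma$ the opposite vertex.
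For an internal face $\sigma=K|L$ and piecewise constant functions $\rho$ and $q$, we set
\[
|D_\sigma|=\frac{|K|+|L|}{d+1},\qquad
\rho_\sigma=\frac{|K|\rho_K+|L|\rho_L}{|K|+|L|},\qquad
(\nabla q)_\sigma=\frac{|\sigma|}{|D_\sigma|}(q_L-q_K)\,n_{K,\sigma}.
\]
For positive $\rho$, the value $\rho_\sigma$ is comparable to $\max(\rho_K,\rho_L)$.
The symbol $\sum_\sigma$ stands for a sum over internal faces.

The velocity space $W_h$ is the Crouzeix-Raviart space \cite{CR}.
Its elements are piecewise affine vector fields $z$ whose face averages $z_\sigma$ are single-valued and vanish on $\partial\Omega$.
Broken derivatives are denoted by $\nabla_h$ and $\dv_h$, and $\Ss_h$ is defined accordingly.
We set $\av{z}_K=\frac1{d+1}\sum_{\sigma\in\E(K)}z_\sigma$, and use the same notation for any family indexed by the faces.
We have $\sD(\nabla q)_\sigma\cdot z_\sigma=-\int_\Omega q\dv_hz$.
The interpolate $\Pi\varphi\in W_h$ of $\varphi\in C^1_c(\Omega)^d$ has the same face averages as $\varphi$, and $\nabla_h\Pi\varphi$ is the cell average of $\nabla\varphi$.

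Let $q_*=6$ if $d=3$ and $q_*=3\gamma/(\gamma-1)$ if $d=2$.
We use the following classical facts \cite{CR,Br,BCF}.
For each $z\in W_h$ there is $z^c\in H^1_0(\Omega)^d$ such that, all functions being extended by zero,
\begin{equation}\label{cr}
\|z\|_{q_*}+\|\nabla z^c\|_2+h^{-1}\|z-z^c\|_2+h^{-1}\|\nabla_hz-\nabla z^c\|_{H^{-1}(\R^d)}\lesssim\|\nabla_hz\|_2 .
\end{equation}
If $d=3$ and $q$ is piecewise constant, then
\begin{equation}\label{sob}
\|q\|_6^2\lesssim\sD|(\nabla q)_\sigma|^2+\|q\|_1^2 .
\end{equation}
Finally, let $(f_\sigma)$ be a family of vectors which vanishes on boundary faces.
Its Raviart-Thomas field is
\[
Z|_K=\frac1{d|K|}\sum_{\sigma\in\E(K)}|\sigma|\,(f_\sigma\cdot n_{K,\sigma})\,(x-x_K^\sigma).
\]
Extended by zero, it satisfies $\dv Z=|K|^{-1}\sum_{\sigma\in\E(K)}|\sigma|f_\sigma\cdot n_{K,\sigma}$ on each $K$, with no singular part in $\R^d$.
Moreover, $|Z-c|\lesssim\max_{\sigma\in\E(K)}|f_\sigma-c|$ on $K$ for every constant vector $c$.

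\subsection{On the renormalization of the upwind mass balance}

We write $b(x|y)=b(x)-b(y)-b'(y)(x-y)$.
For $b=H$, the next identity is a local form of the pressure work estimate of \cite{GGHL}.

\begin{lmm}[Renormalized mass balance]\label{renorm}
Let $\rho^*,\rho>0$ be piecewise constant and let $p=\wp(\rho)$.
Let $v_\sigma=z_\sigma+y_\sigma$, with $z\in W_h$ and $y_\sigma=-\alpha_\sigma(\nabla p)_\sigma$, $\alpha_\sigma\ge0$.
Suppose that, for every $K$,
\[
\frac{|K|}\dt(\rho_K-\rho_K^*)+\sum_{\sigma=K|L}|\sigma|\,\rho_\sigma^{\rm up}\,v_\sigma\cdot n_{K,\sigma}=0,
\]
where $\rho^{\rm up}_\sigma=\rho_K$ if $v_\sigma\cdot n_{K,\sigma}\ge0$ and $\rho^{\rm up}_\sigma=\rho_L$ otherwise.
Then, for $b\in C^2((0,\infty))$,
\begin{equation}\label{ren}
\frac{b(\rho)-b(\rho^*)}\dt+\dv Z_b+\pi_b(\rho)\dv_hz+D_b=0 .
\end{equation}
Here $Z_b$ is the Raviart-Thomas field of $b(\rho^{\rm up}_\sigma)v_\sigma+\frac12(\pi_b(\rho_K)+\pi_b(\rho_L))y_\sigma$, and
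\begin{multline*}
D_b|_K=\frac{b(\rho^*_K|\rho_K)}\dt+\sum_{\sigma=K|L}\frac{|\sigma|}{|K|}\Big[(v_\sigma\cdot n_{K,\sigma})^-\,b(\rho_L|\rho_K)\\
+\tfrac12\big(\pi_b(\rho_K)-\pi_b(\rho_L)\big)\,y_\sigma\cdot n_{K,\sigma}\Big].
\end{multline*}
If $b$ is convex, then $D_b\ge0$.
If $|b''|\le cH''$, then $|D_b|\le cD_H$.
\end{lmm}

\begin{proof}
Multiply the mass balance by $b'(\rho_K)$ and use
\begin{gather*}
b'(\rho_K)(\rho_K-\rho_K^*)=b(\rho_K)-b(\rho_K^*)+b(\rho_K^*|\rho_K),\\
b'(\rho_K)\rho^{\rm up}_\sigma=b(\rho^{\rm up}_\sigma)+\pi_b(\rho_K)-b(\rho^{\rm up}_\sigma|\rho_K).
\end{gather*}
In the term $\pi_b(\rho_K)y_\sigma$, split $\pi_b(\rho_K)$ into the half sum and the half difference of $\pi_b(\rho_K)$ and $\pi_b(\rho_L)$.
This gives \eqref{ren}.
If $b$ is convex, then $\pi_b$ is non-decreasing, and $y_\sigma\cdot n_{K,\sigma}$ is a non-negative multiple of $p_K-p_L$; hence $D_b\ge0$.
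The last assertion follows, since $D_b$ is linear in $b$ and $cH\pm b$ is convex.
\end{proof}

\subsection{A test field for the control of the pressure}

The following lemma is the Euclidean counterpart of the periodic construction of \cite{HPZ}, which relies on barycentric optimal transport \cite{ABC,GJ}.
We give a direct proof.

\begin{lmm}[A monotone field attached to a measure]\label{field}
Let $\Lambda\ge1$.
To each compactly supported probability measure $\omega$ on $\R^d$ one can associate the gradient $G_\omega$ of a convex function, in such a way that:
\begin{enumerate}
\item[(i)] $|G_\omega|\le1$ and $G_\omega$ is $\Lambda$-Lipschitz;
\item[(ii)] if $Y$ and $Y'$ are random variables with laws $\omega$ and $\omega'$, then
\[
\mathbb E|G_\omega(Y)-G_{\omega'}(Y')|^2\le\Lambda\,\mathbb E\big[(G_\omega(Y)-G_{\omega'}(Y'))\cdot(Y-Y')\big];
\]
\item[(iii)] if $0\le f\,{\rm d}x\le\omega$, then $\dv G_\omega\ge\min(\Lambda,f^{1/d})$ a.e.
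\end{enumerate}
\end{lmm}

\begin{proof}
Let $B$ be the closed unit ball.
For $\psi\in C(B)$, set
\[
\psi^*(x)=\max_{z\in B}(x\cdot z-\psi(z)),\qquad
\varphi_\psi(y)=\min_{x}\Big(\psi^*(x)+\frac\Lambda2|y-x|^2\Big).
\]
The function $\varphi_\psi$ is the Moreau envelope of a convex $1$-Lipschitz function.
It is therefore convex, and $G=\nabla\varphi_\psi$ satisfies (i).
The minimum is attained at $x(y)=y-G(y)/\Lambda$, and $G(y)\in\partial\psi^*(x(y))$.
If $\psi$ is convex, Fenchel duality gives
\begin{equation}\label{dual}
\varphi_\psi(y)=\max_{z\in B}\Big(y\cdot z-\psi(z)-\frac{|z|^2}{2\Lambda}\Big),
\end{equation}
and the maximum is attained only at $z=G(y)$.

We minimize $\mathcal J(\psi)=\int\varphi_\psi\,{\rm d}\omega+|B|^{-1}\int_B\psi$ over $C(B)$.
Suppose that $\omega$ is supported in $\{|y|\le R\}$, and let $\tilde\psi(z)=\max_{|x|\le R+1}(x\cdot z-\psi^*(x))$.
Then $\tilde\psi\le\psi$, and $\tilde\psi^*(x)\le\psi^*(x)$ for $|x|\le R+1$, so that $\mathcal J(\tilde\psi)\le\mathcal J(\psi)$.
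The function $\tilde\psi$ is convex and $(R+1)$-Lipschitz, and $\mathcal J$ is continuous and invariant under the addition of constants.
By Ascoli's theorem, $\mathcal J$ has a convex minimizer $\psi$.
We set $G_\omega=G=\nabla\varphi_\psi$.

Let $\chi\in C(B)$ be convex, or $\chi=-\psi$.
Differentiating $\mathcal J(\psi+\epsilon\chi)$ at $\epsilon=0^+$ by means of \eqref{dual}, we get $\int\chi(G)\,{\rm d}\omega\le|B|^{-1}\int_B\chi$.
In particular, equality holds for $\chi=\psi$.
With $W=G_\omega(Y)$ and $W'=G_{\omega'}(Y')$, we thus have $\mathbb E\psi(W')\le|B|^{-1}\int_B\psi=\mathbb E\psi(W)$.
The strong concavity in \eqref{dual} gives
\[
Y\cdot(W-W')-\psi(W)+\psi(W')-\frac{|W|^2-|W'|^2}{2\Lambda}\ge\frac{|W-W'|^2}{2\Lambda}.
\]
Taking expectations and adding the symmetric inequality yields (ii).

Let $\Gamma$ be the set of $y$ such that $\psi^*$ is differentiable at $x(y)$.
The Lipschitz map $y\mapsto x(y)$ sends the complement of $\Gamma$ into a null set.
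By the area formula, $\det(I-\nabla G/\Lambda)=0$ a.e. outside $\Gamma$.
Since $\nabla G$ is symmetric and non-negative, $\dv G\ge\Lambda$ there.
Now let $\chi\in C(B)$ be non-negative.
We have
\[
\varphi_{\psi+\epsilon\chi}(y)-\varphi_\psi(y)\le(\psi+\epsilon\chi)^*(x(y))-\psi^*(x(y))\le0,
\]
and, for $y\in\Gamma$, the middle term is $-\epsilon\chi(G(y))+o(\epsilon)$.
Minimality then gives $\int_\Gamma\chi(G)\,{\rm d}\omega\le|B|^{-1}\int_B\chi$.
Hence, for every compact set $S\subset\Gamma$,
\[
\int_Sf\le|B|^{-1}|G(S)|\le\int_S\det\nabla G .
\]
Therefore $\det\nabla G\ge f$, and so $\dv G\ge f^{1/d}$, a.e. on $\Gamma$.
\end{proof}

\section{A pressure correction scheme}\label{sec:scheme}

\subsection{Time semi-discrete formulation}

Let $\dt=T/N$ and $t_n=n\dt$, and let $\kappa\ge0$ and $M\ge1$ be two parameters.
A time step consists of a linear prediction
\[
\frac{\rho^n\tu^{n+1}-\rho^{n-1}u^n}\dt+\dv(\tu^{n+1}\otimes\rho^nv^n)-\dv\Ss(\tu^{n+1})=0,
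\]
followed by the correction
\[
\left|\begin{array}{l}
u^{n+1}=\tu^{n+1}+\mathcal C\big(-\dt\,\nabla p^{n+1}/\rho^n\big),\qquad v^{n+1}=u^{n+1}-\kappa\nabla p^{n+1}/\rho^{n+1},\\[1ex]
(\rho^{n+1}-\rho^n)/\dt+\dv(\rho^{n+1}v^{n+1})=0,\qquad p^{n+1}=\wp(\rho^{n+1}).
\end{array}\right.
\]
Here $\mathcal C$ is the pointwise projection onto the ball of center $0$ and radius $2|\tu^{n+1}|+M$.
After elimination of the velocities, the correction is a scalar problem for the pressure.

This algorithm differs from that of \cite{GGHL} in the following ways.
It is non-incremental, and the density is shifted in time as in \cite{HLS}, so that no density prediction or renormalization step is needed.
The advecting velocity contains a stabilization of Rhie-Chow type \cite{RC}, which will be of first order.
Finally, the velocity correction is capped.
The cap controls the mass flux where $\rho^n\ll\rho^{n+1}$, and it is inactive as long as $\dt|\nabla p^{n+1}|\le M\rho^n$.

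\subsection{Spatial discretization}

We set $\tau=h+\dt$ and suppose that $\tau\le1$.
Let $\rho_0^\tau=\min(\rho_0,1/\tau)$, and let $m^0_K$ be the average of $\rho_0^\tau u_0$ on $K$.
The scheme is initialized by
\[
\rho^{-1}_K=\rho^0_K=\tau+\frac1{|K|}\int_K\rho_0^\tau,\qquad
\rho_\sigma^0u^0_\sigma=\frac{|K|m^0_K+|L|m^0_L}{|K|+|L|},\qquad v^0=0 .
\]
For each ordered pair $(K,L)$ of neighbouring cells, with $\sigma=K|L$, let
\[
F^n_{KL}=|\sigma|\,\rho^n_K\,(v^n_\sigma\cdot n_{K,\sigma})^+ .
\]
The momentum convection is upwinded with these fluxes:
\[
c^n(z,\xi)=\sum_{(K,L)}F^n_{KL}\big(\av{z\cdot\xi}_K-\av z_K\cdot\av\xi_L\big).
\]
For $0\le n<N$, the two steps read as follows.

\smallskip\noindent
1 -- Find $\tu^{n+1}\in W_h$ such that, for all $\xi\in W_h$,
\begin{equation}\label{pred}
\sD\frac{\rho^n_\sigma\tu^{n+1}_\sigma-\rho_\sigma^{n-1}u^n_\sigma}\dt\cdot\xi_\sigma+c^n(\tu^{n+1},\xi)+\int_\Omega\Ss_h(\tu^{n+1}):\nabla_h\xi=0 .
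\end{equation}
2 -- Find $\rho^{n+1}\ge0$ and $u^{n+1},v^{n+1}\in W_h$ such that, with $p^{n+1}=\wp(\rho^{n+1})$,
\begin{equation}\label{corr}
\left|\begin{array}{ll}
u^{n+1}_\sigma=\tu^{n+1}_\sigma+w^{n+1}_\sigma,\quad& w^{n+1}_\sigma=\mathcal C\big(-\dt\,(\nabla p^{n+1})_\sigma/\rho_\sigma^n\big),\\[1ex]
v^{n+1}_\sigma=u^{n+1}_\sigma+\tilde w^{n+1}_\sigma,&\tilde w^{n+1}_\sigma=-\kappa\,(\nabla p^{n+1})_\sigma/\rho_\sigma^{n+1},\\[1ex]
\multicolumn2l{\displaystyle\frac{|K|}\dt(\rho_K^{n+1}-\rho_K^n)+\sum_{\sigma=K|L}(F^{n+1}_{KL}-F^{n+1}_{LK})=0 .}
\end{array}\right.
\end{equation}
By the definition of $\mathcal C$, we have $|w^{n+1}_\sigma|\le2|\tu_\sigma^{n+1}|+M$, and there is $\eta_\sigma^{n+1}\ge0$ such that
\begin{equation}\label{eta}
\begin{gathered}
(\rho^n_\sigma+\eta^{n+1}_\sigma)\,w^{n+1}_\sigma=-\dt\,(\nabla p^{n+1})_\sigma,\\
|w^{n+1}_\sigma|=2|\tu^{n+1}_\sigma|+M\quad\mbox{if }\eta^{n+1}_\sigma>0 .
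\end{gathered}
\end{equation}
Thus Lemma \ref{renorm} applies with $z=\tu^{n+1}$ and $y=w^{n+1}+\tilde w^{n+1}$.
We denote the corresponding terms by $Z_b^{n+1}$ and $D_b^{n+1}$.

\subsection{Stability analysis}

The discrete energy is
\[
E^n=\frac12\sD\rho_\sigma^{n-1}|u^n_\sigma|^2+\int_\Omega H(\rho^n).
\]

\begin{thrm}[Stability of the scheme]\label{stab}
For any $\gamma>1$ and any choice of the parameters, the scheme has a solution.
Every solution has a positive density, conserves the total mass, and satisfies
\begin{multline}\label{energy}
\dt\int_\Omega\Ss_h(\tu^{n+1}):\nabla_h\tu^{n+1}+\frac12\sD\rho_\sigma^{n-1}|\tu^{n+1}_\sigma-u^n_\sigma|^2\\
+\frac\dt2\int_\Omega D_H^{n+1}\le\mathcal D^{n+1}:=E^n-E^{n+1}.
\end{multline}
In addition,
\begin{multline}\label{diss}
\int_\Omega H(\rho^n|\rho^{n+1})+\sD\Big[(\rho^n_\sigma+\eta^{n+1}_\sigma)|w^{n+1}_\sigma|^2+\kappa\,\dt\frac{|(\nabla p^{n+1})_\sigma|^2}{\rho_\sigma^{n+1}}\Big]\\
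\le\dt\int_\Omega D^{n+1}_H\le2\mathcal D^{n+1}.
\end{multline}
\end{thrm}

\begin{proof}
We have $\av z_K\cdot\av z_L\le\frac12\av{|z|^2}_K+\frac12\av{|z|^2}_L$.
The mass balance of the previous step, which is trivial for $n=0$, then gives
\begin{equation}\label{cpos}
c^n(z,z)\ge\frac12\sum_K\av{|z|^2}_K\sum_{\sigma=K|L}(F^n_{KL}-F^n_{LK})=-\sD\frac{\rho^n_\sigma-\rho_\sigma^{n-1}}{2\dt}|z_\sigma|^2 .
\end{equation}
So \eqref{pred} is coercive.

Consider the compact convex set of non-negative densities with the same mass as $\rho^n$.
On this set, the first two lines of \eqref{corr} define $v$ as a continuous function of the density, with $\tilde w_\sigma=0$ if $\rho_\sigma=0$, because $\gamma>1$.
For given $v$, the third line is a linear system with a non-singular M-matrix.
Its solution is positive, has the same mass as $\rho^n$, and depends continuously on $v$.
Brouwer's theorem provides a solution of \eqref{corr}, and every solution is positive.

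We now omit the superscript $n+1$.
The first inequality in \eqref{diss} follows from the expression of $D_H$, since $\pi_H=\wp$.
Taking $\xi=\tu$ in \eqref{pred} and using \eqref{cpos}, we get
\[
\frac12\sD\big[\rho^n_\sigma|\tu_\sigma|^2-\rho^{n-1}_\sigma|u^n_\sigma|^2+\rho_\sigma^{n-1}|\tu_\sigma-u^n_\sigma|^2\big]+\dt\int_\Omega\Ss_h(\tu):\nabla_h\tu\le0 .
\]
Next, multiply \eqref{eta} by $u_\sigma=\tu_\sigma+w_\sigma$.
Since $w_\sigma\cdot u_\sigma\ge\frac12|w_\sigma|^2$ when $\eta_\sigma>0$, we obtain
\[
\frac12\sD\rho^n_\sigma(|u_\sigma|^2-|\tu_\sigma|^2)\le\dt\int_\Omega p\dv_h\tu+\frac12\sD(\rho^n_\sigma+\eta_\sigma)|w_\sigma|^2 .
\]
The last term is at most $\frac\dt2\int_\Omega D_H$.
Finally, \eqref{ren} with $b=H$ gives
\[
\int_\Omega(H(\rho)-H(\rho^n))+\dt\int_\Omega(p\dv_h\tu+D_H)=0 .
\]
The sum of these three relations is \eqref{energy}.
\end{proof}

By the convexity of $(\rho,m)\mapsto|m|^2/\rho$, we have $\limsup_{\tau\to0}E^0\le E_0$ and $E^0\lesssim1$.
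In particular, $\sum_n\mathcal D^n\lesssim1$.

\section{Convergence analysis}\label{sec:conv}

\subsection{The convergence theorem}

From now on, we choose
\begin{equation}\label{param}
M=1+|\ln\tau|\qquad\mbox{and}\qquad\kappa=\tau .
\end{equation}
If $\gamma>d/2$ and $h\le\dt$, the choice $\kappa=0$ is allowed as well.

On $I_n=(t_n,t_{n+1})$, we set $\rho=\rho^{n+1}$, $p=p^{n+1}$ and $\tu=\tu^{n+1}$.
We add an index $j$ only when a sequence has to be distinguished from its limit.

\begin{thrm}[Convergence of the scheme]\label{main}
Assume \eqref{range}.
Consider shape regular meshes and time steps such that $h_j\to0$ and $\dt_j\to0$, and let $(\rho_j,\tu_j)$ be any solutions of \eqref{pred}--\eqref{corr} with the parameters above.
Then there is a renormalized weak solution $(\rho,u)$ of \eqref{ns} such that, along a subsequence,
\[
\begin{array}{ll}
\rho_j\to\rho&\mbox{in }L^q(\Omega_T)\mbox{ for }q<\gamma,\mbox{ and in }L^\gamma((0,T)\times\Omega')\mbox{ for }\Omega'\Subset\Omega,\\[.5ex]
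(\tu_j,\nabla_h\tu_j)\rightharpoonup(u,\nabla u)\ &\mbox{weakly in }L^2(\Omega_T).
\end{array}
\]
\end{thrm}

The proof occupies the rest of this section.
The case $\gamma\le d/2$ means that $d=3$ and $4/3<\gamma\le3/2$.

\subsection{Consistency of the scheme}

On $I_n\times K$, with $\theta=(t-t_n)/\dt$, we define
\begin{gather*}
\hat u=\av{\tu^{n+1}}_K,\qquad\check\rho=(1-\theta)\rho_K^{n-1}+\theta\rho_K^n,\qquad b_h=(1-\theta)b(\rho^n_K)+\theta b(\rho_K^{n+1}),\\
m_{K,\sigma}=(1-\theta)\rho_K^{n-1}u^n_\sigma+\theta\rho^n_Ku_\sigma^{n+1},\qquad m=\av{m_{K,\cdot}}_K,\\
X=\max_{\sigma\in\E(K)}\Big[\sqrt{\rho_K^{n-1}}\,(|u^n_\sigma|+|\tu_\sigma|)+\sqrt{\rho_K^n}\,(|\tu_\sigma|+|u^{n+1}_\sigma|)\Big].
\end{gather*}
By Theorem \ref{stab}, $X$ is bounded in $L^\infty L^2$.
Let $\delta_K$ be the oscillation of the values of $\rho^{n-1},\rho^n,\rho^{n+1}$ on $K$ and its neighbours.
Let $\rho^\sharp_K$ be the maximum of $\rho^{n-1}$ and $\rho^n$ on the same cells.
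All the consistency errors are measured by
\begin{multline*}
e|_{I_n\times K}=\sum_{\sigma\in\E(K)}\Big[\sqrt{\delta_K}\,|\tu_\sigma|+\sqrt{\rho_K^n}\,|\tu_\sigma-\hat u_K|+\sqrt{\rho_\sigma^{n-1}}\,|u^n_\sigma-\tu_\sigma|+\sqrt{\rho^n_\sigma}\,|v^n_\sigma-\tu_\sigma|\\
+\sqrt{\rho^n_\sigma}\,|w^{n+1}_\sigma|+\sqrt{\rho^{n+1}_\sigma}\,\big(|w_\sigma^{n+1}|+|\tilde w_\sigma^{n+1}|\big)\Big],
\end{multline*}
where only the second term is present for a boundary face.

\begin{lmm}[Size of the errors]\label{errors}
There is $\beta\in(0,1/5]$, equal to $1/5$ if $\gamma\le d/2$, such that
\begin{gather}
\sum_n\dt\sD|(\nabla p^{n+1})_\sigma|\lesssim\tau^{-1/2},\qquad\sum_n\dt\,\|p^{n+1}-p^n\|_1\lesssim\tau^{1/2},\label{tv}\\
\|e\|_{L^1L^2}\lesssim\tau^\beta.\label{e}
\end{gather}
If $\gamma\le d/2$, we also have
\begin{equation}\label{high}
\sum_{n=-1}^N\dt\,\big(\|\rho^n\|_5^{5/3}+\|\rho^n\|_{23/9}^{23/9}\big)\lesssim\tau^{-1}.
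\end{equation}
\end{lmm}

\begin{proof}
If $\kappa=\tau$, the first bound in \eqref{tv} follows from \eqref{diss} and the Cauchy-Schwarz inequality.
If $\kappa=0$, then $\tau\le2\dt$ and, by \eqref{eta}, $\dt|\nabla p|\le\rho^n|w|+\eta|w|^2$ on each face; we conclude again by \eqref{diss}.
The second bound follows from
\begin{equation}\label{breg}
H(x|y)\gtrsim(x-y)^2\max(x,y)^{\gamma-2},
\end{equation}
which gives $|\wp(x)-\wp(y)|\lesssim H(x|y)^{1/2}\max(x,y)^{\gamma/2}$.

\emph{Proof of \eqref{high}.}
We have $|x^{\gamma-1/2}-y^{\gamma-1/2}|\le|x^\gamma-y^\gamma|/\max(x,y)^{1/2}$.
Hence \eqref{diss} and \eqref{sob}, applied to $\rho^{\gamma-1/2}$, give $\sum_{n\ge1}\dt\|\rho^n\|_{6\gamma-3}^{2\gamma-1}\lesssim1/\tau$.
As $\gamma>4/3$, the first term of \eqref{high} is bounded for $n\ge1$.
For $n\le0$, we use $\rho^0\le2/\tau$, which gives $\dt\|\rho^0\|_5^{5/3}\lesssim\tau^{-2/9}$.
The second term is bounded by H\"older's inequality, $\|\rho\|_{23/9}^{23/9}\le\|\rho\|_5^{5/3}\|\rho\|_{4/3}^{8/9}$.

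\emph{Oscillations of the density.}
Let $[q]$ be the function equal to the largest jump of $q$ across the internal faces of each cell.
Then
\[
\|\delta\|_q\lesssim\|[\rho^{n+1}]\|_q+\|\rho^{n+1}-\rho^n\|_q+\|\rho^n-\rho^{n-1}\|_q\quad\mbox{on }I_n .
\]
Recall that $|p_K-p_L|\lesssim h|(\nabla p)_\sigma|$.
If $\gamma>d/2$, we use $|x-y|^\gamma\le|x^\gamma-y^\gamma|$ and \eqref{tv}, and we get $\|\delta\|_{L^1L^\gamma}\lesssim\tau^{1/(2\gamma)}$.

If $\gamma\le d/2$, we have
\[
|\rho_K-\rho_L|\lesssim h\,\frac{|(\nabla p)_\sigma|}{\sqrt{\rho_\sigma}}\,\rho_\sigma^{3/2-\gamma}.
\]
The last factor is bounded in $L^\infty L^6$, so $\|[\rho]\|_{L^1L^{3/2}}\lesssim h\tau^{-1/2}\le\tau^{1/2}$.
Moreover, by \eqref{breg} and by interpolation of $L^2$ between $L^{4/3}$ and $L^5$,
\begin{align*}
\|\rho^{n+1}-\rho^n\|_{3/2}&\lesssim(\mathcal D^{n+1})^{1/2}\|1+\rho^n+\rho^{n+1}\|_2^{1/3}\\
&\lesssim(\mathcal D^{n+1})^{1/2}\big(1+\|\rho^n\|_5+\|\rho^{n+1}\|_5\big)^{5/33}.
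\end{align*}
With \eqref{high}, this gives $\|\delta\|_{L^1L^{3/2}}\lesssim\tau^{1/2-1/11}=\tau^{9/22}$.

\emph{Proof of \eqref{e}.}
Let $(q_0,q_1)=(\gamma,\gamma)$ if $\gamma>d/2$, and $(q_0,q_1)=(3/2,5)$ otherwise.
Then $2q_0'\le q_*$, where $q'$ denotes the conjugate exponent of $q$.
For $n\ge1$, we have $|u^n_\sigma|\le3|\tu^n_\sigma|+M$ and
\begin{gather*}
\sqrt{\rho^n_\sigma}\,|v^n_\sigma-\tu_\sigma|\le\sqrt{\rho^n_\sigma}\,|\tilde w^n_\sigma|+\sqrt{\rho_\sigma^{n-1}}\,|u^n_\sigma-\tu_\sigma|+\sqrt{\delta_K}\,(|u^n_\sigma|+|\tu_\sigma|),\\
\sqrt{\rho^{n+1}_\sigma}\,|w^{n+1}_\sigma|\le\sqrt{\rho^n_\sigma}\,|w^{n+1}_\sigma|+\sqrt{\delta_K}\,(2|\tu_\sigma|+M).
\end{gather*}
By scaling on each cell, the $L^{2q_1'}$ norm of $\max_\sigma|\tu_\sigma-\hat u_K|$ is at most $Ch^{1-d/(2q_1)}\|\nabla_h\tu\|_2$.
Using H\"older's inequality, \eqref{cr} and Theorem \ref{stab}, we obtain on $I_n$
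\begin{multline*}
\|e\|_2\lesssim\|\delta\|_{q_0}^{1/2}\big(M+\|\nabla_h\tu^n\|_2+\|\nabla_h\tu^{n+1}\|_2\big)\\
+h^{1-d/(2q_1)}\|\rho^n\|_{q_1}^{1/2}\|\nabla_h\tu^{n+1}\|_2+\Big(\frac\tau\dt(\mathcal D^n+\mathcal D^{n+1})\Big)^{1/2}.
\end{multline*}
For $n=0$, the same bound holds with $\tu^0=0$, $\mathcal D^0=0$ and an additional term $\|X\|_2\lesssim1$.
Therefore
\[
\|e\|_{L^1L^2}\lesssim M\|\delta\|_{L^1L^{q_0}}^{1/2}+h^{1-d/(2q_1)}\Big(\sum_n\dt\|\rho^n\|_{q_1}\Big)^{1/2}+\tau^{1/2}.
\]
If $\gamma>d/2$, this is bounded by a positive power of $\tau$.
Otherwise, it is bounded by $C(M\tau^{9/44}+\tau^{7/10-3/10}+\tau^{1/2})\lesssim\tau^{1/5}$.
\end{proof}

Let $\mathcal B$ be the set of functions $b\in C^2([0,\infty))$ such that $b(0)=0$ and $b''$ has compact support in $(0,\infty)$.
Such a function is Lipschitz, $\pi_b$ is bounded, and $|b(z)|+|\pi_b(z)|\lesssim z$.
On $I_n$, we set $Z_b=Z_b^{n+1}$ and $D_b=D_b^{n+1}$.
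We also let $Z$ be the Raviart-Thomas field of the mass flux $\rho^{n,\rm up}_\sigma v^n_\sigma$ of the previous step.

\begin{prpstn}[Weak form of the scheme]\label{weak}
For $b\in\mathcal B$, the following relations hold in the sense of distributions:
\begin{align}
\partial_t\check\rho+\dv Z&=0&&\mbox{in }(0,T)\times\R^d,\label{wmass}\\
\partial_tb_h+\dv Z_b+\pi_b(\rho)\dv_h\tu+D_b&=0&&\mbox{in }(0,T)\times\R^d,\label{wren}\\
\partial_t\mm+\dv\big(Q+pI-\Ss_h(\tu)\big)&=-\mathfrak r&&\mbox{in }\Omega_T.\label{wmom}
\end{align}
Here $\mm=m-\dv\mathbb M$, and $\mathfrak r$ is a measure of total variation $O(1/M)$.
Moreover,
\begin{gather}
|m|+h^{-1}|\mathbb M|\lesssim\sqrt{\check\rho}\,X,\qquad|m-\check\rho\hat u|\lesssim\sqrt{\check\rho}\,e,\qquad|Z-\check\rho\hat u|\lesssim\sqrt{\rho^\sharp}\,e,\label{c1}\\
\|Q-\check\rho\,\hat u\otimes\hat u\|_1+\|Z_b-b_h\hat u\|_1\lesssim\|e\|_2,\label{c2}
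\end{gather}
and $\|D_b\|_{L^1(\Omega_T)}\le C\sup(|b''|/H'')$ with $C$ independent of $b$.
\end{prpstn}

\begin{proof}
Relations \eqref{wmass} and \eqref{wren} and the bound on $D_b$ follow from Lemma \ref{renorm} and Theorem \ref{stab}.

Take $\xi=\Pi\varphi$ in \eqref{pred}, and substitute $\rho^n_\sigma\tu_\sigma=\rho^n_\sigma u^{n+1}_\sigma+\dt(\nabla p)_\sigma+\eta_\sigma w_\sigma$.
The pressure and viscous terms give $\int_\Omega(\Ss_h(\tu)-pI):\nabla\varphi$.
The terms $\eta_\sigma w_\sigma$ define $\mathfrak r$, whose total variation is at most
\[
\sum_n\sD\eta_\sigma|w_\sigma|\le\frac1M\sum_n\sD\eta_\sigma|w_\sigma|^2\lesssim\frac1M .
\]
The time derivative is that of $\sum_K|K|\av{m_{K,\cdot}\cdot\xi}_K$.
By the divergence theorem,
\[
\xi_\sigma=\frac1{|K|}\int_K\Big(\varphi+\frac1d\nabla\varphi\,(x-x^\sigma_K)\Big).
\]
This sum is thus equal to $\int_\Omega(m\cdot\varphi+\mathbb M:\nabla\varphi)$, with $\mathbb M=\frac1d\av{m_{K,\cdot}\otimes(x-x_K^\cdot)}_K$.
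Since $\xi_\sigma-\av\xi_K=\nabla_h\xi|_K(x_\sigma-x_K)$, we have $c^n(\tu,\xi)=-\int_\Omega Q:\nabla\varphi$, where
\begin{multline*}
|K|\,Q_K=\sum_{\sigma=K|L}(F^n_{KL}\hat u_K-F^n_{LK}\hat u_L)\otimes(x_\sigma-x_K)\\
-\Big(\sum_{\sigma=K|L}F^n_{KL}\Big)\av{(\tu-\hat u_K)\otimes(x_\cdot-x_K)}_K .
\end{multline*}
This proves \eqref{wmom}.

The first two bounds of \eqref{c1} are immediate.
The third one follows from
\[
|\rho^{n,\rm up}_\sigma v^n_\sigma-\check\rho_K\hat u_K|\le\rho_\sigma^{n,\rm up}|v^n_\sigma-\tu_\sigma|+|\rho_\sigma^{n,\rm up}-\check\rho_K||\tu_\sigma|+\check\rho_K|\tu_\sigma-\hat u_K| .
\]
The same decomposition at the level $n+1$ gives $|Z_b-b_h\hat u|\lesssim(\rho^\sharp+\delta)^{1/2}e$, hence the bound on $Z_b$.

Finally, let $K'$ be the upwind cell of $\sigma\in\E(K)$ for $v^n$, with $K'=K$ on the boundary.
Set
\[
f=\sqrt{\check\rho_K}\,\hat u_K,\qquad f'=\sqrt{\rho^n_{K'}}\,\hat u_{K'},\qquad g=\sqrt{\rho^n_{K'}}\,v^n_\sigma .
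\]
Then $F^n_{KL}\hat u_K-F^n_{LK}\hat u_L=|\sigma|(g\cdot n_{K,\sigma})f'$, and
\[
|g-f|+|f'-f|\lesssim e_K+e_{K'},\qquad|f|+|f'|\lesssim X_K+X_{K'} .
\]
We have $\sum_{\sigma\in\E(K)}|\sigma|\,n_{K,\sigma}\otimes(x_\sigma-x_K)=|K|I$.
So the contribution of the first sum to $Q_K$ differs from $f\otimes f$ by at most $C\sum_{K'}(e_K+e_{K'})(X_K+X_{K'})$.
The contribution of the second one is at most $C(X_K+e_K)\min(X_K,e_K)\lesssim X_Ke_K$.
As $\|X\|_2\lesssim1$, we get \eqref{c2}.
\end{proof}

We shall regularize these equations in space.
We write $f^\ell=f*J_\ell$, where $J_\ell(x)=c\,\ell^{-d}(1-|x|^2/\ell^2)_+^9$ has integral one.
The first sum in \eqref{tv} is the time integral of the total variation of $p$.
Hence, for $\Omega'\Subset\Omega$ and $\ell$ small,
\begin{equation}\label{transl}
\sup_{|y|\le\ell}\|p(\cdot,\cdot+y)-p\|_{L^1((0,T)\times\Omega')}\lesssim\ell\,\tau^{-1/2}.
\end{equation}

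\subsection{Integrability of the pressure}

\begin{prpstn}[Tails of the pressure]\label{tail}
Let $\Omega'\Subset\Omega$ be open.
For $\tau$ small enough and all $R\ge1$,
\begin{equation}\label{tails}
\int_0^T\!\!\int_{\Omega'}p\,\mathbf 1_{\{\rho>R\}}\lesssim R^{-1/(2d)}+\tau^\beta .
\end{equation}
Consequently, as $\tau\to0$, the pressure is equi-integrable on $(0,T)\times\Omega'$.
Moreover, there is $r\in(\frac{2d}{d+2},2)$, independent of $\Omega'$, such that $m$ and $\mathbb M/h$ are bounded in $L^3(0,T;L^r(\Omega'))$.
\end{prpstn}

\begin{proof}
\underline{\emph{Step 1}}: the regularized fields.
Take $\ell=\tau^{3/4}$, so that $h/\ell\le\tau^{1/4}$.
On a ball $B_0$ containing a unit neighbourhood of $\ov\Omega$, set
\[
\varrho=1+\check\rho^{\,\ell},\qquad\hat m=(\check\rho\hat u)^\ell,\qquad\mathsf v=Z^\ell/\varrho,\qquad\mathsf a=\mm^\ell/\varrho .
\]
By \eqref{wmass}, $\partial_t\varrho+\dv(\varrho\mathsf v)=0$.

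For $|y-y'|\le2h$, we have $J_\ell(y)\lesssim J_\ell(y')+\ell^{-d}(h/\ell)^9\le J_\ell(y')+1$.
Hence
\[
(\rho^\sharp)^\ell\lesssim1+(\rho^{n-1})^\ell+(\rho^n)^\ell\lesssim\frac{\varrho}{\theta(1-\theta)} .
\]
We also have $|\nabla J_\ell|^2\lesssim\ell^{-d-2}J_\ell$.
By \eqref{c1} and the Cauchy-Schwarz inequality in the convolutions, we deduce that
\begin{equation}\label{close}
\Big\|\frac{\hat m}{\sqrt\varrho}\Big\|_2+\Big\|\frac{\mm^\ell}{\sqrt\varrho}\Big\|_2\lesssim1,\qquad
\Big\|\frac{\mm^\ell-\hat m}{\sqrt\varrho}\Big\|_2+\Big\|\frac{Z^\ell-\hat m}{\sqrt\varrho}\Big\|_2\lesssim\varepsilon(t),
\end{equation}
where $\varepsilon(t)=(\theta(1-\theta))^{-1/2}\|e\|_2+\tau^{1/4}$.
As $e$ is constant on each $I_n$, \eqref{e} gives $\int_0^T\varepsilon\lesssim\tau^\beta$.

The tensor $\Sigma=(\check\rho\hat u\otimes\hat u)^\ell-\hat m\otimes\hat m/\varrho$ is symmetric and non-negative, and $\|\Sigma\|_1\lesssim1$.
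We have
\[
\hat m\otimes\hat m-\mm^\ell\otimes Z^\ell=(\hat m-\mm^\ell)\otimes\hat m+\mm^\ell\otimes(\hat m-Z^\ell).
\]
So \eqref{c2} and \eqref{close} yield
\begin{equation}\label{sigma}
\|Q^\ell-\mathsf a\otimes Z^\ell-\Sigma\|_1\lesssim\varepsilon(t).
\end{equation}

\underline{\emph{Step 2}}: the test field.
Let $\Phi\in C_c^\infty(\Omega)^d$ be equal to the identity on $\Omega'$, and let $\Lambda=R^{1/d}$.
The mass $c_0=\int_{B_0}\varrho$ is constant in time and bounded.
Let $G_t$ be the field given by Lemma \ref{field} for the image of $\varrho(t)\,{\rm d}x/c_0$ under $\Phi$, and set
\[
V(t,x)=\nabla\Phi(x)^{\sf T}\,G_t(\Phi(x)).
\]
This field is bounded and supported in $\operatorname{supp}\Phi$.
It is the gradient of $\varphi\circ\Phi$, where $G_t=\nabla\varphi$.
Mollifying $\varphi$ and applying the chain rule, we see that $\nabla V$ is symmetric, with $-CI\le\nabla V\le C\Lambda I$.
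Since $\int_\Omega\dv V=0$, it follows that
\begin{equation}\label{V2}
\|\nabla V\|_2^2\lesssim1+\Lambda\int_\Omega\operatorname{tr}(\nabla V+CI)\lesssim\Lambda .
\end{equation}
On $\Omega'$, we have $V=G_t$, and the image measure dominates $\varrho\,{\rm d}x/c_0$.
Therefore $\dv V\gtrsim\min(\Lambda,\varrho^{1/d})$ on $\Omega'$.

\underline{\emph{Step 3}}: the time derivative.
The field $\mathsf v$ is Lipschitz in $x$ and compactly supported in $B_0$.
Its flow $x_t$ transports $\varrho(0)\,{\rm d}x$ to $\varrho(t)\,{\rm d}x$.
In the Hilbert space $L^2(B_0,\varrho(0)\,{\rm d}x)^d$, consider
\[
Y(t)=\Phi(x_t),\qquad W(t)=G_t(Y(t)),\qquad P(t)=(\nabla\Phi\,\mathsf a)(t,x_t).
\]
Then $(P,W)=\int_\Omega\mm^\ell\cdot V$, which is bounded uniformly in $t$ and $\Lambda$.

By Lemma \ref{field}(ii), $W$ is Lipschitz in time; in particular, $V$ is measurable.
The same lemma gives $\|\dot W\|^2\le\Lambda(\dot W,\dot Y)$ a.e., that is, $\|\dot W-\frac\Lambda2\dot Y\|\le\frac\Lambda2\|\dot Y\|$.
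Since $\dot Y=(\nabla\Phi\,\mathsf v)(t,x_t)$, \eqref{close} yields
\[
(P,\dot W)\ge\frac\Lambda2\big((P,\dot Y)-\|P\|\,\|\dot Y\|\big)\ge-\Lambda\|P\|\,\|\dot Y-P\|\ge-C\Lambda\,\varepsilon(t).
\]
On the other hand, $\varrho(\partial_t+\mathsf v\cdot\nabla)\mathsf a=\partial_t\mm^\ell+\dv(\mathsf a\otimes Z^\ell)$.
For $\ell$ small, the regularization of \eqref{wmom} holds on $\operatorname{supp}\Phi$, and so
\begin{multline*}
(\dot P,W)=\int_\Omega\big(Q^\ell-\mathsf a\otimes Z^\ell+p^\ell I-\Ss_h(\tu)^\ell\big):\nabla V-\int_\Omega\mathfrak r^\ell\cdot V\\
+\int_\Omega\varrho\,\nabla^2\Phi(\mathsf a,\mathsf v)\cdot G_t(\Phi).
\end{multline*}
The last term is $O(1+\varepsilon(t))$ by \eqref{close}, and $\Sigma:\nabla V\ge-C\operatorname{tr}\Sigma$.
We integrate $\frac{\rm d}{{\rm d}t}(P,W)$ over $(0,T)$ and use \eqref{sigma}, \eqref{V2} and the lower bounds on $\dv V$.
This gives
\begin{equation}\label{virial}
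\int_0^T\!\!\int_{\Omega'}p^\ell\min(\Lambda,\varrho^{1/d})\lesssim\Lambda^{1/2}+\Lambda\tau^\beta .
\end{equation}

\underline{\emph{Step 4}}: proof of \eqref{tails}.
On the set where $\rho>R$ and $\check\rho^{\,\ell}\ge\rho/2$, the minimum in \eqref{virial} is at least $\Lambda/2$.
By \eqref{transl}, the integral of $p$ over this set is at most $C(\Lambda^{-1/2}+\tau^\beta+\tau^{1/4})$.

Consider now a point where $\check\rho^{\,\ell}(x)<\rho(x)/2$.
By Markov's inequality, the set of $y$ such that $\check\rho(x-y)<\frac34\rho(x)$ has $J_\ell$-measure at least $1/3$.
Hence
\[
p(x)\lesssim\int J_\ell(y)\,|\wp(\check\rho(x-y))-p(x)|\,{\rm d}y .
\]
Since $|\wp(\check\rho)-p|\le|p^{n+1}-p^n|+|p^n-p^{n-1}|$, the integral of the right hand side is $O(\tau^{1/4})$, by \eqref{tv} and \eqref{transl}.
This proves \eqref{tails}, and the equi-integrability follows.

\underline{\emph{Step 5}}: the momentum.
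By \eqref{c1}, the $L^{2q/(q+1)}(\Omega')$ norms of $m$ and $\mathbb M/h$ are at most $C\|\check\rho\|_{L^q(\Omega')}^{1/2}$.
If $\gamma>d/2$, we take $q=\gamma$.
Otherwise, we fix $q$ such that $3/2<q<\min(\gamma+1/6,\,14/9)$.
We apply \eqref{tails} to the dyadic levels $R\le1/\tau$, and \eqref{high} to the set $\{\rho>1/\tau\}$:
\[
\int_0^T\!\!\int_{\Omega'}\rho^q\lesssim1+\sum_{R=2^i\le1/\tau}R^{q-\gamma}\big(R^{-1/6}+\tau^{1/5}\big)+\tau^{23/9-q-1}\lesssim1 .
\]
As $\dt\|\rho^0\|_q^q\lesssim\tau^{1+\gamma-q}$, the same bound holds for $\check\rho$.
We conclude with $r=2q/(q+1)$, since $2q>3$.
\end{proof}

\subsection{The effective viscous flux}

We now consider the sequence of Theorem \ref{main}.
We extract subsequences without further notice, for countably many functions $b$, and we denote weak limits by an overline.
Thus $\ov b$ is the limit of $b(\rho_j)$ and $\ov p$ is the limit of $p_j$ in $L^1_{\rm loc}$.
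We denote by $\rho$ the limit of $\rho_j$, and by $u$ the limit of $\tu_j^c$ in $L^2H^1_0$.
By \eqref{cr}, $\tu_j\rightharpoonup u$ and $\nabla_h\tu_j\rightharpoonup\nabla u$.
By \eqref{tv}, $\check\rho_j-\rho_j$ and $b_h-b(\rho_j)$ tend to zero in $L^1(\Omega_T)$.

The following is a variant of \cite[Lemma 5.1]{Li}.

\begin{lmm}[Convergence of products]\label{prod}
Let $(E,E')$ be $(L^\infty L^\infty,L^1L^1)$ or $(L^3L^q,L^{3/2}L^{q'})$ with $1<q<\infty$, all norms being local in $\Omega$.
Suppose that $f_j\to f$ weakly-$*$ in $E$, and that $\partial_tf_j=\dv F_j+F'_j$ with $F_j,F_j'$ bounded in $L^1L^1$.
Suppose that $g_j\rightharpoonup g$ in $E'$, and that $g_j(\cdot,\cdot+y)-g_j\to0$ in $E'$ as $y\to0$, uniformly in $j$.
Then $f_jg_j\to fg$ in the sense of distributions.
\end{lmm}

\begin{proof}
Let $\zeta$ be a test function.
The difference $\iint f_j\zeta g_j-\iint f_j^\epsilon\zeta g_j=\iint f_j(\zeta g_j-(\zeta g_j)^\epsilon)$ tends to zero with $\epsilon$, uniformly in $j$.
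For fixed $\epsilon$, the sequence $f_j^\epsilon$ is locally bounded in $L^\infty\cap W^{1,1}$, so it converges to $f^\epsilon$ in measure.
As $g_j$ is equi-integrable, $\iint f_j^\epsilon\zeta g_j\to\iint f^\epsilon\zeta g$.
It remains to let $\epsilon\to0$.
\end{proof}

Let $\alpha_0=d(1/r-1/2)\in(0,1)$.
From now on, we take $\ell=\tau^\alpha$ with $1/2<\alpha<\min(1,1/(2\alpha_0))$.
Then
\begin{equation}\label{scale}
h/\ell\to0,\qquad\ell\,\tau^{-1/2}\to0,\qquad\tau^{1/2}\ell^{-\alpha_0}\to0 .
\end{equation}
Let $U=(\tu^c)^\ell$, which is bounded in $L^2H^1(\R^d)$.
By \eqref{cr} and interpolation, for every $q<q_*$,
\begin{equation}\label{U}
\|(\nabla_h\tu)^\ell-\nabla U\|_{L^2L^2}+\sup_{|y|\le\ell}\|\hat u(\cdot,\cdot+y)-U\|_{L^2L^q}\to0 .
\end{equation}
Note that $r'<q_*$ and $\gamma'<q_*$.
Locally in $\Omega$, the sequence $\mm^\ell$ is bounded in $L^3L^r$, and $\mm^\ell-m^\ell\to0$ in this space.

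We claim that, for some $s>1$ and locally in $\Omega$,
\begin{equation}\label{Q}
Q^\ell-\mm^\ell\otimes U\to0\quad\mbox{in }L^1L^s .
\end{equation}
Indeed, \eqref{c1}, \eqref{c2} and \eqref{e} give $\|(Q-m\otimes\hat u)^\ell\|_{L^1L^s}\lesssim\tau^\beta\ell^{-d(1-1/s)}$, which tends to zero for $s$ close to $1$.
The difference $(m\otimes\hat u)^\ell-\mm^\ell\otimes U$ tends to zero by \eqref{U} and H\"older's inequality.
We also take $s$ so close to $1$ that $\mm^\ell\otimes U$ is bounded in $L^{6/5}L^s$.

Lemma \ref{prod} applies with $g_j=U$, and with $f_j=\check\rho$, $b_h$ or $\mm^\ell$.
It gives successively
\begin{equation}\label{lims}
m\rightharpoonup\rho u,\qquad b_hU\rightharpoonup\ov b\,u,\qquad Z_b\rightharpoonup\ov b\,u,\qquad\mm^\ell\otimes U\rightharpoonup\rho u\otimes u .
\end{equation}
The first three limits hold weakly in $L^1(\Omega_T)$, and the last one weakly in $L^1((0,T)\times\Omega')$ for $\Omega'\Subset\Omega$.

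\begin{prpstn}[Effective viscous flux identity]\label{evf}
Let $\nu=\mu+\lambda$.
For every bounded $b\in\mathcal B$,
\[
\ov{p\,b}-\ov p\;\ov b=\nu\big(\ov{b\dv_h\tu}-\ov b\dv u\big)\quad\mbox{a.e. in }\Omega_T .
\]
\end{prpstn}

\begin{proof}
\underline{\emph{Step 1}}: an equation for the potential of the momentum.
Let $\chi\in C_c^\infty(\Omega)$ and $A=\Delta^{-1}\dv(\chi\mm^\ell)$, where $\Delta^{-1}$ is the Newtonian potential.
Let $\RR=\nabla^2\Delta^{-1}$, which is bounded on $L^q(\R^d)$ for $1<q<\infty$.
Then $\nabla A=\RR(\chi\mm^\ell)$ is bounded in $L^3L^r$ and, by Young's inequality, $\|\nabla A\|_{L^3L^2}\lesssim\ell^{-\alpha_0}$.

Set $\Theta=\mm^\ell\otimes U+p^\ell I-\Ss(U)$.
We apply $\Delta^{-1}\dv(\chi\,\cdot)$ to the regularization of \eqref{wmom}, and we use \eqref{U}, \eqref{Q} and the bound on $\mathfrak r$.
We get
\[
\partial_tA=-\RR:(\chi\Theta)+\Delta^{-1}\dv(\Theta\nabla\chi)+o(1),
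\]
where $o(1)$ tends to zero in $L^1((0,T)\times B_1)$ for every ball $B_1$.
We have $\RR:(fI)=f$ and $\RR:\nabla(\chi U)=\dv(\chi U)$.
Hence
\begin{equation}\label{A}
\partial_tA+U\cdot\nabla A=-\chi(p^\ell-\nu\dv U)+N_1+N_2+o(1),
\end{equation}
with
\begin{align*}
N_1&=U\cdot\RR(\chi\mm^\ell)-\RR:(\chi\mm^\ell\otimes U),\\
N_2&=\mu\big(U\cdot\nabla\chi-\RR:(U\otimes\nabla\chi)\big)+\Delta^{-1}\dv(\Theta\nabla\chi).
\end{align*}
The terms $U\cdot\nabla A$, $N_1$ and $N_2$ are locally bounded in $L^q$ in space and time, for some $q>1$.
By Proposition \ref{tail}, $\chi p^\ell$ is equi-integrable, and so $\partial_tA$ is equi-integrable too.
Thus $A$ converges in $L^1((0,T)\times B_1)$ to a limit $\ov A$, and $\partial_tA\rightharpoonup\partial_t\ov A$ in this space.
Lemma \ref{prod}, with $f_j=\nabla A$, gives
\begin{equation}\label{DA}
\partial_tA+U\cdot\nabla A\rightharpoonup\partial_t\ov A+u\cdot\nabla\ov A .
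\end{equation}

\underline{\emph{Step 2}}: the terms $N_1$ and $N_2$.
We check that their spatial translates converge in $L^1L^1$, locally and uniformly in $j$.
This is clear for $N_2$, because $U$ is bounded in $L^2H^1$ and the kernel of $\Delta^{-1}\dv$ is locally integrable.

In $N_1$, replacing $U$ by $U^\epsilon$ makes an error in $L^1L^s$ which tends to zero with $\epsilon$, uniformly in $j$.
For fixed $\epsilon$, the field $U^\epsilon$ is bounded in $L^2W^{1,\infty}$.
The resulting commutator acts on $\chi\mm^\ell$ through the kernel $k(x-y)(U^\epsilon(x)-U^\epsilon(y))$, where $k$ is the kernel of $\RR$.
This is bounded by $C\|\nabla U^\epsilon\|_\infty|x-y|^{1-d}$.
After a smooth splitting, the part of the kernel near the diagonal has an arbitrarily small norm on $L^1$, and the remaining part is Lipschitz in $x$.
This proves the claim, and Lemma \ref{prod} yields
\begin{equation}\label{N}
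b_h(N_1+N_2)\rightharpoonup\ov b\;\ov{N_1+N_2}.
\end{equation}

\underline{\emph{Step 3}}: truncation of the potential.
Write $Z_b=Z_b'+Z_b''$, where $Z_b''$ gathers the terms containing $\tilde w$.
As $|b(z)|+|\pi_b(z)|\lesssim\min(1,z)\le\sqrt z$, \eqref{diss} gives $\|Z_b''\|_{L^2L^2}\lesssim\tau^{1/2}$.
The field $Z_b'-b_h\hat u$ is $O(M)$ in $L^2L^{q_*}$, thanks to the cap, and it is $O(\tau^\beta)$ in $L^1L^1$.
Since $M$ is logarithmic, interpolation and \eqref{U} give $Z_b'-b_hU\to0$ in $L^{3/2}L^{r'}$.

Let $\Psi=A-\ov A^{\,\ell}$.
Its gradient is bounded in $L^3L^r$ and is $O(\ell^{-\alpha_0})$ in $L^3L^2$.
By \eqref{scale}, we obtain
\begin{equation}\label{Zb}
\|(Z_b-b_hU)\cdot\nabla\Psi\|_{L^1(\Omega_T)}\to0 .
\end{equation}
Let $\zeta\in C_c^\infty(\Omega_T)$ and $\epsilon>0$.
We test \eqref{wren} with $\zeta\max(-\epsilon,\min(\Psi,\epsilon))$.
The terms $b_h$, $Z_b$, $\pi_b(\rho_j)\dv_h\tu$ and $D_b$ are all bounded in $L^1(\Omega_T)$, so that
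\[
\Big|\iint_{\{|\Psi|<\epsilon\}}\zeta\,\big(b_h\partial_t\Psi+Z_b\cdot\nabla\Psi\big)\Big|\lesssim\epsilon .
\]
By \eqref{Zb}, we may replace $Z_b$ by $b_hU$ as $j\to\infty$.
The integrand is then equi-integrable, and the measure of $\Omega_T\cap\{|\Psi|\ge\epsilon\}$ tends to zero.
Letting $j\to\infty$ and then $\epsilon\to0$, we get $\iint\zeta b_h(\partial_t\Psi+U\cdot\nabla\Psi)\to0$.
Now $\partial_t\ov A^{\,\ell}\to\partial_t\ov A$ in $L^1(\Omega_T)$ and $\nabla\ov A^{\,\ell}\to\nabla\ov A$ in $L^3L^r$, while $b_hU\rightharpoonup\ov bu$ in $L^{3/2}L^{r'}$.
Therefore
\begin{equation}\label{bDA}
b_h(\partial_tA+U\cdot\nabla A)\rightharpoonup\ov b\,(\partial_t\ov A+u\cdot\nabla\ov A).
\end{equation}

\underline{\emph{Step 4}}: conclusion.
We compare the limit of \eqref{A} multiplied by $b_h$ with the product of $\ov b$ and the limit of \eqref{A}.
By \eqref{DA}, \eqref{N} and \eqref{bDA},
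\[
\chi\,b_h(p^\ell-\nu\dv U)\rightharpoonup\chi\,\ov b\,(\ov p-\nu\dv u).
\]
We may replace $b_h$ by $b(\rho_j)$ by equi-integrability, and $p^\ell$ by $p_j$ by \eqref{transl}.
Finally, \eqref{transl} implies that $(\zeta\chi b(\rho_j))^\ell-\zeta\chi b(\rho_j)\to0$ in $L^2$.
Together with \eqref{U}, this allows us to replace $\dv U$ by $\dv_h\tu$.
As $\chi$ is arbitrary, the identity follows.
\end{proof}

\subsection{Passage to the limit}

We now complete the proof of Theorem \ref{main}.
We follow Feireisl's argument \cite{Fe,FNP}, with an additional measure which comes from the numerical dissipation.

Since $\rho^0_j\to\rho_0$ in $L^\gamma(\Omega)$, relations \eqref{wren} and \eqref{lims} give, for $b\in\mathcal B$,
\begin{equation}\label{limren}
\partial_t\ov b+\dv(\ov b\,u)+\ov{\pi_b\dv_h\tu}+\ov D_b=0\quad\mbox{on }[0,T)\times\R^d,
\end{equation}
with initial value $b(\rho_0)$.
The measure $\ov D_b$ has total variation at most $C\sup(|b''|/H'')$, and it is non-negative if $b$ is convex.
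For $b(z)=z$, this is the mass balance.

Let $T_1\in\mathcal B$ be concave and non-decreasing, equal to $z$ on $[0,1]$ and constant on $[3,\infty)$.
Set $T_k(z)=kT_1(z/k)$.
For $k\ge1$, we have
\begin{equation}\label{Tk}
\|\ov D_{T_k}\|+\|\ov{T_k}-\rho\|_{L^1(\Omega_T)}+\|T_k(\rho)-\rho\|_{L^1(\Omega_T)}+\|\pi_{T_k}(\rho_j)\|_{L^1(\Omega_T)}\lesssim k^{1-\gamma}.
\end{equation}

\underline{\emph{Step 1}}: bound on the oscillations.
We have
\[
a|T_k(x)-T_k(y)|^{\gamma+1}\le(\wp(x)-\wp(y))(T_k(x)-T_k(y)).
\]
By convexity and concavity, $\ov p\ge\wp(\rho)$ and $\ov{T_k}\le T_k(\rho)$.
For any compact set $S\subset\Omega_T$, Proposition \ref{evf} thus gives
\begin{align*}
a\limsup_j\iint_S|T_k(\rho_j)-T_k(\rho)|^{\gamma+1}&\le\iint_S(\ov{pT_k}-\ov p\;\ov{T_k})\\
&=\nu\lim_j\iint_S(T_k(\rho_j)-\ov{T_k})\dv_h\tu_j\\
&\le C\limsup_j\|T_k(\rho_j)-T_k(\rho)\|_{L^2(S)},
\end{align*}
with $C$ independent of $k$ and $S$.
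Since $\gamma+1>2$ and $T_k$ is bounded, we obtain
\begin{equation}\label{osc}
\sup_k\Big(\limsup_j\|T_k(\rho_j)-T_k(\rho)\|_{L^{\gamma+1}(\Omega_T)}+\|\ov{T_k}-T_k(\rho)\|_{L^{\gamma+1}(\Omega_T)}\Big)<\infty .
\end{equation}
By \eqref{Tk} and interpolation, $\ov{T_k}-T_k(\rho)\to0$ in $L^2(\Omega_T)$ as $k\to\infty$.

\underline{\emph{Step 2}}: the limit is renormalized.
Extend $\ov{T_k}$ by $T_k(\rho_0)$ and $u$ by $0$ for $t<0$, so that \eqref{limren} holds across $t=0$.
Let $b\in C^1$ with $b'=0$ on $[L,\infty)$.
We mollify \eqref{limren}, written for $T_k$, first in space and then in time, and we apply the chain rule.
We then remove the two regularizations in the reverse order.
As $\ov{T_k}$ is bounded and $u\in L^2H^1(\R^d)$, the spatial commutator tends to zero in $L^1$ \cite[Lemma II.1]{DL}.
We get
\[
\partial_tb(\ov{T_k})+\dv(b(\ov{T_k})u)+\pi_b(\ov{T_k})\dv u=-b'(\ov{T_k})\,\ov{\pi_{T_k}\dv_h\tu}+\mu_k,
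\]
where $\mu_k$ is a measure such that $\|\mu_k\|\le\|b'\|_\infty\|\ov D_{T_k}\|\to0$.

The $L^1$ norm of the first term on the right hand side is at most
\[
C\limsup_j\|\pi_{T_k}(\rho_j)\|_{L^2(\{\ov{T_k}\le L\})}.
\]
Since $|\pi_{T_k}|\le T_k$, \eqref{osc} bounds $\pi_{T_k}(\rho_j)$ in $L^{\gamma+1}(\{\ov{T_k}\le L\})$, uniformly in $k$ as $j\to\infty$.
By \eqref{Tk} and interpolation, this term tends to zero as $k\to\infty$.
We thus obtain Definition \ref{def}(i).
By linearity, the renormalized equation also holds for every $b\in\mathcal B$.

\underline{\emph{Step 3}}: strong convergence of the density.
For integers $k\ge1$, the function $S_k=T_k-T_{1/k}\in\mathcal B$ is bounded and non-decreasing.
Let $b_k\in\mathcal B$ be the convex function which vanishes near $0$ and satisfies $b_k''(z)=S_k'(z)/z$.
Then $\pi_{b_k}=S_k$.

Passing to the limit in $(p_j-\ov p)\big(S_k(\rho_j)-S_k(\wp^{-1}(\ov p))\big)\ge0$ gives $\ov{pS_k}\ge\ov p\;\ov{S_k}$.
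By Proposition \ref{evf}, $\ov{S_k\dv_h\tu}\ge\ov{S_k}\dv u$.
We subtract the renormalized equation for $b_k(\rho)$ from \eqref{limren} and integrate.
For a.e. $t$,
\[
\int_\Omega(\ov{b_k}-b_k(\rho))(t)\le\int_0^t\!\!\int_\Omega(S_k(\rho)-\ov{S_k})\dv u .
\]
The right hand side tends to zero as $k\to\infty$, by Step 1 and since $0\le T_{1/k}\le3/k$.

For $i\le k$, the function $b_k-b_i$ is convex, so that $0\le\ov{b_i}-b_i(\rho)\le\ov{b_k}-b_k(\rho)$.
Hence $\ov{b_i}=b_i(\rho)$ for all $i$.
As $b_i'$ is bounded, it follows that $\iint b_i(\rho_j|\rho)\to0$.
Since $b_i''(z)=1/z$ on $[3/i,i]$ and $i$ is arbitrary, $\rho_j\to\rho$ in measure.
The bound in $L^\infty L^\gamma$ and Proposition \ref{tail} give the convergences stated in the theorem, and $\ov p=\wp(\rho)$.

\underline{\emph{Step 4}}: momentum balance and energy inequality.
By construction, $\mm(0)\to\rho_0u_0$ in the sense of distributions on $\Omega$.
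The tensor $Q$ is bounded in $L^1(\Omega_T)$, so $Q$ and $Q^\ell$ have the same limit.
By \eqref{Q} and \eqref{lims}, we can pass to the limit in \eqref{wmom}, which gives Definition \ref{def}(ii).

Finally, by \eqref{energy}, for $t\in I_n$,
\[
\int_\Omega\Big(\tfrac12\rho^n|\av{u^{n+1}}|^2+H(\rho^{n+1})\Big)+\int_0^t\!\!\int_\Omega\Ss_h(\tu):\nabla_h\tu\le E^0 .
\]
By \eqref{e}, the function equal to $\rho^n\av{u^{n+1}}$ on $I_n$ differs from $m$ by $o(1)$ in $L^1(\Omega_T)$.
We integrate against a non-negative function of $t$, and use the weak lower semicontinuity of convex functionals, in particular of $\iint|m|^2/\rho$.
This gives Definition \ref{def}(iii) and completes the proof of Theorem \ref{main}. \qed

\section{Conclusion}

We have constructed a pressure correction scheme for the barotropic Navier-Stokes equations which is stable for any time step, and which converges, up to a subsequence, without any relation between the time step and the mesh size.
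The admissible exponents are all $\gamma>1$ in two dimensions and all $\gamma>4/3$ in three dimensions.
As a by-product, we obtain the existence of weak solutions in this range in Lipschitz polyhedra, with the no-slip condition.

Some questions remain open.
The theorem concerns the algorithm \eqref{pred}--\eqref{corr}, and we do not claim that the incremental algorithm of \cite{GGHL} converges.
In three dimensions, one would like to reach every $\gamma>1$, and our proof does not.
The threshold $4/3$ comes from the viscous contribution $\Lambda^{1/2}$ in \eqref{virial}, as in \cite{HPZ}.
The estimates of \cite{LZ} suggest that it can be lowered, but we know of no general existence theorem for $\gamma\le9/8$, even at the continuous level.

\end{document}
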